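\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\si}{si}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\St}{St}
\newcommand{\elem}{\varepsilon}
\newcommand{\del}{\!\setminus\!}

\begin{document}
\sloppy
\title[Quadratic growth-rates are polynomial]{The densest matroids in quadratically dense classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h(n)$ be the largest size of a simple matroid of rank at most $n$ in a given minor-closed class. Geelen and Nelson characterised the classes for which $h(n)=\binom{n+1}{2}$ for all large $n$. We extend their theorem to every class in which $h$ grows quadratically. For all large $n$, the value $h(n)$ is attained by a matroid with a spanning $M(K_{n+1})$-restriction, and $h(n)=a\binom{n+1}{2}+bn+c$ for fixed integers $a$, $b$ and $c$. This settles three conjectures of Geelen, Gerards and Whittle.
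\end{abstract}
\maketitle

\section{Introduction}

Let $\cM$ be a class of matroids that is \emph{minor-closed}, meaning closed under minors and isomorphism. Its \emph{growth-rate function} $h_{\cM}(n)$ is the largest size of a simple member of rank at most $n$, and a simple $M\in\cM$ is \emph{extremal} if $|M|=h_{\cM}(r(M))$. The class is \emph{quadratically dense} if it contains the graphic matroids and there is a constant $c_0$ with $h_{\cM}(n)\le c_0n^2$ for all $n$. Our main result is the following.

\begin{theorem}\label{main}
For each quadratically dense minor-closed class $\cM$ there are integers $a\ge1$, $b$ and $c$ such that, for all sufficiently large $n$,
\begin{enumerate}
\item\label{main1} $h_{\cM}(n)=a\binom{n+1}{2}+bn+c$, and
\item\label{main2} some extremal rank-$n$ matroid in $\cM$ has an $M(K_{n+1})$-restriction.
\end{enumerate}
\end{theorem}

By the Growth-rate Theorem of Geelen, Kabell, Kung and Whittle (see \cite{gkw}), a minor-closed class that omits some simple rank-$2$ matroid has linear growth, is quadratically dense, or has exponential growth. Geelen and Nelson \cite{gnexp} found the eventual form of $h_{\cM}$ in the exponential case.

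For the quadratic case, they proved in \cite{gn} that a simple matroid $M$ of large rank with more than $\binom{r(M)+1}{2}$ elements has, as a minor, either $U_{2,\ell+2}$ or a nongraphic single-element extension of a large clique. Thus, if a quadratically dense class exceeds $\binom{n+1}{2}$ infinitely often, then its members with a spanning clique already do so. Part (\ref{main2}) of Theorem~\ref{main} says that this holds with any function in place of $\binom{n+1}{2}$. Geelen and Nelson deduced that there is a gap above $\binom{n+1}{2}$ in the possible growth-rate functions. Part (\ref{main1}) gives the eventual form of all quadratic growth-rate functions, as conjectured by Geelen, Gerards and Whittle \cite[Conjecture 7.4]{ggw}.

The strongest earlier general result that we know is due to Geelen, Nelson and Walsh \cite{gnw}. They show that a quadratically dense class either contains all $\Gamma$-lift matroids for some nontrivial finite group $\Gamma$, or satisfies $h_{\cM}(n)=|\Gamma|\binom n2+O(n)$ for a finite group $\Gamma$ whose frame matroids all lie in $\cM$. They also obtain exact answers for several classes whose extremal members are Dowling geometries; for complex-representable matroids, Kroeker and Lund \cite{kl} have extended this to every rank. For classes represented over a finite field, Grace and van Zwam \cite{gvz} obtain an eventually polynomial growth rate conditionally, from a hypothesis on the structure of highly connected matroids. Theorem~\ref{main} has no error term, allows lift matroids, and assumes no representation. On the other hand, our proof does not compute $b$, $c$, or the rank from which the formula holds.

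\subsection*{Consequences}

Following \cite{ggw}, an \emph{$(a,t)$-frame matroid} is a matroid with a basis $V\cup T$, where $|T|=t$, such that each fundamental circuit contains at most two elements of $V$ and, for all distinct $u,v\in V$, there are $a$ elements spanned by $T\cup\{u,v\}$ but by neither $T\cup\{u\}$ nor $T\cup\{v\}$. The next result confirms Conjectures 7.3 and 7.5 of \cite{ggw}.

\begin{corollary}\label{conjs}
Let $\cM$ and $a$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item For each $k$, every extremal matroid in $\cM$ of sufficiently large rank is vertically $k$-connected.
\item There is an integer $t\ge0$ such that $\cM$ contains an $(a,t)$-frame matroid of each rank $n\ge t$.
\end{enumerate}
\end{corollary}

Theorem~\ref{main} also sharpens known estimates for particular classes. A rank-$n$ integer matrix is \emph{$\Delta$-modular} if its $n\times n$ subdeterminants have absolute value at most $\Delta$. The matroids of such matrices form a minor-closed class with growth rate $\binom{n+1}{2}+O(n)$; see \cite{gnw,pswx}. Hence we have the following, which was known for $\Delta\le3$ (see \cite{ow,pwx}).

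\begin{corollary}
For each integer $\Delta\ge1$ there are integers $b$ and $c$ such that, for all large $n$, the maximum number of nonzero, pairwise nonparallel columns in a rank-$n$ $\Delta$-modular matrix is $\binom{n+1}{2}+bn+c$.
\end{corollary}

The proof of Theorem~\ref{main} studies the number of points lost on contracting an element. We control this number for matroids with a nearly spanning clique (Section~\ref{charts}), and show that it usually drops by at most $a$ when some other element is contracted (Section~\ref{conflicts}). A rank-$r$ matroid in $\cM$ of quadratic size has a clique-like minor with far more than $r$ elements (Section~\ref{large}). We can contract towards this minor while spoiling only boundedly many of its elements at each step, so most are never spoiled (Section~\ref{surplus}). It follows that the long lines through a typical element of an extremal matroid nearly span it. Unlike vertical connectivity, this property survives contraction, and it allows an exact count (Sections~\ref{cones} and~\ref{final}).

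\section{Preliminaries}

Our notation follows Oxley \cite{oxley}. We write $\elem(M)$ for the number of points (rank-$1$ flats) of $M$, and $\cU(\ell)$ for the class of matroids without a $U_{2,\ell+2}$-minor. A line is \emph{long} if it has at least three points. A matroid $M$ is \emph{vertically $k$-connected} if $E(M)$ has no partition into nonspanning sets $A,A'$ with $r_M(A)+r_M(A')<r(M)+k-1$.

We use four known theorems. The first is due to Geelen and Whittle \cite{gw}.

\begin{theorem}\label{linear}
For all integers $\ell,m\ge2$ there is a number $d$ such that each $M\in\cU(\ell)$ with $\elem(M)>d\,r(M)$ has an $M(K_m)$-minor.
\end{theorem}

A matroid is \emph{framed} by a basis $B$ if each element is spanned by at most two elements of $B$. Every contraction of it is then framed by a subset of $B$. If also each pair of elements of $B$ lies in a triangle, the matroid is a \emph{$B$-clique}, or a \emph{framed clique}. For example, $M(K_n)$ is a framed clique. For an element $e$ of a matroid $N$, we call $N/e$ an \emph{elementary projection} of $N\del e$, and $N\del e$ an \emph{elementary lift} of $N/e$. The next two results are due to Geelen and Nelson. They are special cases of \cite[Theorem 1.2]{gnspan} and \cite[Corollary 8.6]{gn} respectively.

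\begin{theorem}\label{spanning}
For all integers $\ell,m\ge2$ there is an integer $d$ such that, if $M\in\cU(\ell)$ has a spanning $B$-clique restriction and no rank-$m$ projective geometry minor, then some sequence of at most $d$ elementary lifts and projections turns $M$ into a matroid framed by $B$.
\end{theorem}

\begin{theorem}\label{link}
For all integers $\ell\ge2$ and $t\ge1$ there is an integer $n$ such that, if $M\in\cU(\ell)$ is vertically $(t+1)$-connected and has an $M(K_n)$-minor, and $r_M(X)\le t$, then $M$ has a rank-$t$ minor that has $M|X$ as a restriction and has an $M(K_{t+1})$-restriction.
\end{theorem}

The last is due to Kostochka \cite{kos} and Thomason \cite{tho}.

\begin{theorem}\label{kt}
There is a constant $d$ such that, for each $u\ge2$, every simple graph of average degree at least $du\sqrt{\log u}$ has a $K_u$-minor.
\end{theorem}

The \emph{loss} of a nonloop $e$ of a matroid $M$ is
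\[\delta_M(e)=\elem(M)-\elem(M/e)=1+\sum_{L}\bigl(\elem(M|L)-2\bigr),\]
where $L$ ranges over the long lines through $e$. Passing to a restriction cannot increase the loss. The \emph{star} $\St_M(e)$ is the union of $\{e\}$ and the long lines through $e$.

\begin{lemma}\label{star}
Let $M$ be a matroid with $E(M)=A\cup A'$. If $e\notin\cl_M(A)$, then $\St_M(e)\subseteq\cl_M(A')$. In particular, if $M$ is a framed clique, then $A$ or $A'$ is spanning.
\end{lemma}
\begin{proof}
We have $e\in A'$. A long line through $e$ has at most one point in $\cl_M(A)$, so it has two points in $A'$. If $M$ is a $B$-clique and $A$ is not spanning, choose $e\in B-\cl_M(A)$ and note that $B\subseteq\St_M(e)$.
\end{proof}

\emph{For the rest of the paper we fix a quadratically dense minor-closed class $\cM$.} All constants may depend on $\cM$. Write $h=h_{\cM}$, and fix $\ell\ge2$ and $c_0$ with $\cM\subseteq\cU(\ell)$ and $h(n)\le c_0n^2$. The projective geometries in $\cM$ have bounded rank, so Theorem~\ref{spanning} applies to $\cM$. Let $\alpha$ be the largest integer for which
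\[h(n)\ge\alpha\tbinom n2-O(n).\]
It exists, and $1\le\alpha\le2c_0$. For $k\ge0$, let $\cM_k$ be the class of matroids $M\in\cM$ having a set $C$ of rank at most $k$ such that $M/C$ has a spanning framed clique restriction. Simplification does not affect membership of $\cM_k$.

\section{Charts}\label{charts}

We first give coordinates to the matroids in $\cM_k$. The definition relaxes that of an $(a,t)$-frame matroid by allowing long circuits among the vertices.

A \emph{chart} of a simple matroid $M$ is a pair $(F,V)$, where $F$ is a flat and $V\subseteq E(M)-F$ is a set of \emph{vertices}, such that
\begin{enumerate}[(C1)]
\item every set of at most six vertices is independent in $M/F$,
\item every element of $M$ is spanned by $F$ and at most two vertices, and
\item every pair of vertices lies in a triangle of $M/F$.
\end{enumerate}
For $U\subseteq V$, write $[U]=\cl_M(F\cup U)$. By (C1), we have $[U]\cap[U']=[U\cap U']$ whenever $|U\cup U'|\le6$. So each element $x$ has a unique \emph{support} $\sigma(x)\subseteq V$, of size at most two, such that
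\begin{equation}\label{supp}
x\in[U]\iff\sigma(x)\subseteq U\qquad\text{for all $U\subseteq V$ with $|U|\le4$.}
\end{equation}
For distinct vertices $u,v$, let $E_{uv}$ be the set of elements with support $\{u,v\}$. Condition (C3) says that $E_{uv}\neq\varnothing$. The pair $\{u,v\}$ is \emph{heavy} if $|E_{uv}|>\alpha$, and a chart with no heavy pair is \emph{thin}. The \emph{degree} $\deg(v)$ is the number of elements whose support contains $v$. The \emph{width} of the chart is the larger of $r_M(F)$ and the nullity $|V|-r(M/F)$ of $V$ in $M/F$. Thus $|V|$ and $r(M)$ differ by at most the width.

\begin{lemma}\label{chart}
For each $k$ there is an integer $w$ such that each simple $M\in\cM_k$ has a chart of width at most $w$.
\end{lemma}
\begin{proof}
Let $M/C$ have a spanning $B$-clique restriction, where $r_M(C)\le k$. Theorem~\ref{spanning} gives a sequence $M/C=N_0,N_1,\dotsc,N_d$ of elementary lifts and projections, with $d$ bounded and $N_d$ framed by $B$. Each function $\phi_i(X)=|r_{N_i}(X)-r_{N_{i-1}}(X)|$ is nondecreasing and takes values in $\{0,1\}$. Start with $Z=\varnothing$, and add at most six elements at a time to $Z$ for as long as this can increase $\sum_i\phi_i(Z)$. At the end $|Z|\le6d$, and $N_0/Z$ and $N_d/Z$ give the same rank to every set of size at most six.

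Let $V\subseteq B$ frame $N_d/Z$, and let $F=\cl_M(C\cup Z)$. Then (C1) and (C2) hold. Each pair in $V$ lies in a triangle of $M/C$, and this triangle survives in $M/F$ because the pair is independent there. So (C3) holds. Finally $r_M(F)\le k+6d$ and, since $|V|\le r(M/C)$, we have $|V|-r(M/F)\le6d$.
\end{proof}

In the next proof we move scattered pieces into position by contracting elements of the clique, a device used in \cite{gnspan}.

\begin{lemma}\label{heavy}
For each $w$ there is an integer $s$ such that no chart of width at most $w$ of a matroid in $\cM$ has $s$ disjoint heavy pairs.
\end{lemma}
\begin{proof}
Suppose otherwise, and let $n\ge2$. Take such a chart $(F,V)$ of $M\in\cM$ with $\binom n2+n+w$ disjoint heavy pairs. A basis of $M/F$ inside $V$ omits at most $w$ vertices. So there are distinct vertices $z_1,\dotsc,z_n$ and $x_{ij}$, for distinct $i,j\in\{1,\dotsc,n\}$, that together are independent in $M/F$ and such that each pair $\{x_{ij},x_{ji}\}$ is heavy. Let $D$ consist of one element from each set $E_{z_ix_{ij}}$. By exchange, $D\cup\{z_1,\dotsc,z_n\}$ is independent in $M/F$, and $x_{ij}$ is parallel to $z_i$ in $M/(F\cup D)$.

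It follows that $D$ is skew to $F\cup\{x_{ij},x_{ji}\}$ in $M$. So the elements of $E_{x_{ij}x_{ji}}$ are pairwise nonparallel in $M/D$, and each of them forms a triangle with $z_i$ and $z_j$ in $M/(F\cup D)$. The latter fact shows that elements arising from different pairs are also nonparallel in $M/D$. All these elements are spanned by $F\cup\{z_1,\dotsc,z_n\}$ in $M/D$. Hence $h(n+w)\ge(\alpha+1)\binom n2$ for every $n$, contrary to the choice of $\alpha$.
\end{proof}

\begin{lemma}\label{thin}
For each $k$ there is an integer $w(k)$ such that each simple $M\in\cM_k$ has a thin chart of width at most $w(k)$.
\end{lemma}
\begin{proof}
Take $w$ and $(F,V)$ from Lemma~\ref{chart}, and $s$ from Lemma~\ref{heavy}. Let $W$ be the union of a maximal family of disjoint heavy pairs. While $V-W$ contains a circuit of $M/(F\cup W)$ of size at most six, add that circuit to $W$. Each step lowers the nullity of $V-W$ in $M/(F\cup W)$, so we finish with $|W|\le2s+6w$. Now $([W],V-W)$ satisfies (C1), and it inherits (C2) and (C3). Its width is at most $2s+7w$. The new support of an element $x$ is contained in $\sigma(x)-W$, and $W$ meets every heavy pair, so the new chart is thin.
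\end{proof}

\begin{lemma}\label{lines}
Let $(F,V)$ be a thin chart of $M$, and let $e\in E(M)-F$.
\begin{enumerate}[(i)]
\item\label{l1} $\delta_M(e)\le\deg(u)$ for each $u\in\sigma(e)$.
\item\label{l2} For each long line $L$ through $e$ with $L\not\subseteq[\sigma(e)]$, there is a unique $v\in V-\sigma(e)$, called the \emph{type} of $L$, such that $\cl_M([\sigma(e)]\cup L)=[\sigma(e)\cup\{v\}]$.
\item\label{l3} For each $v$, the sum of $|L|-2$ over the lines $L$ of type $v$ is at most $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u\in\sigma(e)$ and let $L$ be a long line through $e$. Any two elements $x,y$ of $L$ span $e$, so $u\in\sigma(x)\cup\sigma(y)$ by (\ref{supp}). Thus at least $|L|-2$ elements of $L-\{e\}$ have $u$ in their support. This gives (\ref{l1}).

Suppose that $L\not\subseteq[\sigma(e)]$, so that $L\cap[\sigma(e)]=\{e\}$. Choose $x\in L-\{e\}$ with $u\in\sigma(x)$. Then $\sigma(x)=\{u,v\}$ for some $v\notin\sigma(e)$, and $L\subseteq[\sigma(e)\cup\{v\}]$. This gives (\ref{l2}), with uniqueness coming from (C1). By (\ref{supp}), each element of $L-\{e\}$ has $v$ in its support, so $|L\cap E_{uv}|\ge|L|-2$. Since $|E_{uv}|\le\alpha$, we obtain (\ref{l3}).
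\end{proof}

Many elements of large loss now force a lower bound on $h$ at every rank.

\begin{lemma}\label{rich}
Let $b$ be an integer such that $h(n)-\alpha\binom{n+1}{2}-bn$ is not bounded below. For each $k$ there is an integer $s$ such that each $M\in\cM_k$ has at most $s$ points of loss at least $\alpha r(M)+b$.
\end{lemma}
\begin{proof}
We may assume that $M$ is simple. Let $(F,V)$ be a thin chart of width at most $w=w(k)$. Call a vertex \emph{rich} if its degree is at least $\alpha r(M)+b$, and let $H$ be the set of rich vertices. By Lemma~\ref{lines}(\ref{l1}), the points in question lie in $[H]$, so it is enough to bound $|H|$.

Call a vertex \emph{removable} if it lies in no seven-element circuit of $(M/F)|V$. At most $7w$ vertices are not removable, since adding to a set a circuit not contained in it raises its nullity. For a removable vertex $v$, let $M'$ be the restriction of $M/v$ to $\{x:v\notin\sigma(x)\}$. If $U\subseteq V-\{v\}$ and $|U|\le6$, then $v\notin[U]$, so contracting $v$ does not change $M|[U]$. Hence $M'$ is simple, and $(F,V-\{v\})$ is a thin chart of $M'$ with the same width and the same supports. Moreover $r(M')=r(M)-1$ and $|M'|=|M|-\deg(v)$. Every other degree drops by at most $\alpha$, so rich vertices stay rich. We call this operation \emph{removing} $v$.

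Remove vertices outside $H$ for as long as one is removable. At most $7w$ vertices outside $H$ remain, and the rank is at least $|H|-w$. From then on, whenever the rank exceeds $15w$ there are more than $14w$ vertices, so some vertex of $H$ is removable; remove it. At rank $j$ this discards at least $\alpha j+b$ elements. We pass through a simple member of $\cM$ of each rank $n$ with $15w\le n\le|H|-w$, so for these $n$ we have
\[h(n)\ge\sum_{j=15w+1}^{n}(\alpha j+b).\]
If $|H|$ could be arbitrarily large, this would hold for all $n\ge15w$, contrary to the choice of $b$.
\end{proof}

\section{Conflicts}\label{conflicts}

Here we examine how contracting one element changes the loss of another. Let $e$ and $f$ be nonparallel nonloops of a matroid $M$. The pair $\{e,f\}$ is \emph{bad} if $M$ has a restriction $N$, containing $e$ and $f$, for which
\[\delta_N(e)-\delta_{N/f}(e)=\elem(N)-\elem(N/e)-\elem(N/f)+\elem(N/\{e,f\})\]
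exceeds $\alpha$. This condition is symmetric in $e$ and $f$. We say that $f$ \emph{crowds} $e$ if more than $\alpha$ planes contain both $f$ and two long lines through $e$ that avoid $f$. We say that $f$ \emph{conflicts with} $e$ if $\{e,f\}$ is bad or $f$ crowds $e$. These relations depend only on the points containing $e$ and $f$, and each holds in $M$ if it holds in a restriction of $M$.

\begin{lemma}\label{witness}
If $f$ conflicts with $e$ in $M$, then it does so in a restriction of $M$ of rank at most $\alpha+3$.
\end{lemma}
\begin{proof}
If $f$ crowds $e$, restrict to the union of $\alpha+1$ of the planes. Otherwise let $N$ be a simple restriction showing that $\{e,f\}$ is bad, and let $L=\cl_N(\{e,f\})$. For $X\supseteq L$, put $g(X)=\delta_{N|X}(e)-\delta_{(N|X)/f}(e)$. In each of $N$, $N/e$, $N/f$ and $N/\{e,f\}$, every parallel class lies either in $L$ or in $P-L$ for a single plane $P\supseteq L$ of $N$. So, for distinct planes $P_1,\dotsc,P_j$ containing $L$,
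\[g(L\cup P_1\cup\dotsb\cup P_j)=g(L)+\sum_{i=1}^j\bigl(g(P_i)-g(L)\bigr).\]
Also $g(L)=|L|-2\ge0$. Keep $L$ and the planes whose term is positive, or just $\alpha+1$ of these planes if there are more. The resulting set $X$ has $g(X)>\alpha$ and rank at most $\alpha+3$.
\end{proof}

The \emph{surplus} of a nonloop $e$ is
\[\gamma_M(e)=\max\{\delta_{M|X}(e)-\alpha r_M(X):e\in X\subseteq E(M)\}.\]

\begin{lemma}\label{tame}
For each $k$ there is an integer $p(k)$ such that, in each $M\in\cM_k$, all but at most $p(k)$ points $e$ have both of the following properties: $\gamma_M(e)\le p(k)$, and at most $p(k)$ points conflict with $e$.
\end{lemma}
\begin{proof}
We may assume that $M$ is simple. Let $(F,V)$ be a thin chart of width at most $w=w(k)$, and set $p(k)=h(w+2)+\alpha(w+2)$. Since $|F|\le p(k)$, it suffices to consider $e\notin F$.

Let $X$ contain $e$, and let $U$ be the set of types of the lines through $e$ that have at least three elements in $X$. Then $U\subseteq\cl_M(F\cup\sigma(e)\cup X)$, and $U$ has nullity at most $w$ in $M/F$, so $|U|\le r_M(X)+2+w$. By Lemma~\ref{lines},
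\[\delta_{M|X}(e)\le|[\sigma(e)]|+\alpha|U|\le\alpha r_M(X)+p(k).\]
So $\gamma_M(e)\le p(k)$.

It remains to show that no $f\notin[\sigma(e)]$ conflicts with $e$. Choose $v\in\sigma(f)-\sigma(e)$. Call a long line through $e$ \emph{safe} if it is not of type $v$; this includes the lines inside $[\sigma(e)]$. Any one or two safe lines lie in a flat $[U']$ with $|U'|\le4$ and $v\notin U'$, so by (\ref{supp}) they do not span $f$. Thus contracting $f$ neither shortens a safe line nor merges two of them. The other lines contribute at most $\alpha$ to the loss of $e$ in any restriction, by Lemma~\ref{lines}(\ref{l3}). So $\{e,f\}$ is not bad. Likewise, if a plane contains $f$ and two long lines through $e$ avoiding $f$, then one of these lines has type $v$, and together with $f$ it spans the plane. There are at most $\alpha$ lines of type $v$, so $f$ does not crowd $e$.
\end{proof}

Write $p_0=p(0)$. Since conflicts have witnesses of bounded rank, the second property transfers to highly connected matroids.

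\begin{lemma}\label{local}
There is an integer $\theta\ge2$ such that, if $M\in\cM$ is vertically $\theta$-connected and has an $M(K_\theta)$-minor, then for all but at most $p_0$ points $e$ of $M$, at most $p_0$ points conflict with $e$.
\end{lemma}
\begin{proof}
Let $t=(p_0+1)^2(\alpha+3)$, take $n$ from Theorem~\ref{link}, and let $\theta=\max(t+1,n)$. If the conclusion fails for $M$, then by Lemma~\ref{witness} it fails for a restriction of $M$ of rank at most $t$. By Theorem~\ref{link}, this is also a restriction of a member of $\cM_0$, which contradicts Lemma~\ref{tame}.
\end{proof}

We fix this $\theta$ from now on.

\section{Large Cliques}\label{large}

This section provides a framed clique minor whose size is much greater than the rank of the original matroid. Any exponent above $1/2$ would serve our purpose.

\begin{theorem}\label{bigclique}
Let $\eta>0$ and let $r$ be sufficiently large. If $M\in\cM$ satisfies $r(M)\le r$ and $\elem(M)\ge\eta r^2$, then $M$ has a framed clique minor of rank at least $r^{2/3}$.
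\end{theorem}

We count small configurations in a minimal minor and then pass to a graph. This strategy comes from \cite{gw} and from Nelson, Norin and Rivera Omana \cite{nnr}. Here Lemma~\ref{local} lets us stop at triangles.

A \emph{triangle graph} in a simple matroid $N$ is a nonempty simple graph $G$ with $V(G)\subseteq E(N)$ whose edges have distinct labels in $E(N)$, so that the ends and the label of each edge form a triangle of $N$.

\begin{lemma}\label{trigraph}
For each $\eta>0$ there exists $\xi>0$ such that, for all sufficiently large $r$, each $M\in\cM$ with $r(M)\le r$ and $\elem(M)\ge\eta r^2$ has a simple minor containing a triangle graph of minimum degree at least $\xi r$.
\end{lemma}
\begin{proof}
Write $\tau(N)$ for the number of triangles of $\si(N)$. Let $\mu=\eta r/7$ and $q=h(\theta)$. Let $M_1$ be a minimal minor of $M$ with $\elem(M_1)>\frac12\eta r\cdot r(M_1)$. Then $M_1$ is simple and nonempty, and each of its elements has loss greater than $\eta r/2$, so lies in more than $\eta r/2-1$ triangles. Hence $|M_1|>q$ and $\tau(M_1)\ge\mu|M_1|$. We may therefore choose a minimal minor $N$ of $M_1$ satisfying
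\[\elem(N)>q\quad\text{and}\quad\tau(N)>\mu(\elem(N)-q).\]
Then $N$ is simple and $|N|^3>\mu$, so $|N|$ is large. For each $e\in E(N)$, both $N\del e$ and $N/e$ have at least $(|N|-1)/\ell>q$ points. By minimality, $e$ lies in more than $\mu$ triangles, and
\begin{equation}\label{drop}
\tau(N)-\tau(N/e)>\mu\,\delta_N(e).
\end{equation}

\begin{claim}
$N$ is vertically $\theta$-connected and has an $M(K_\theta)$-minor.
\end{claim}
\begin{proof}[Proof of claim]
If $N$ is not vertically $\theta$-connected, then $E(N)$ is the union of two proper flats $A,A'$ with $r_N(A\cap A')\le\theta$, and so $|A\cap A'|\le q$. Every triangle lies in $A$ or in $A'$. Each of these flats has an element outside the other, so contains more than $\mu$ triangles, and hence has more than $q$ elements. Minimality gives $\tau(N)\le\mu(|A|+|A'|-2q)\le\mu(|N|-q)$, a contradiction.

Now give the elements of $N$ independent uniform random times in $[0,1]$. The elements that are not spanned by earlier ones form a basis. Each element is on at least $\mu/\ell^2$ long lines, and is outside this basis if two other elements of one such line precede it. Taking expectations,
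\[r(N)\le|N|\int_0^1(1-x^2)^{\mu/\ell^2}\,dx.\]
The integral tends to $0$ as $r$ grows, so Theorem~\ref{linear} gives the minor.
\end{proof}

By Lemma~\ref{local}, some $e\in E(N)$ is crowded by at most $p_0$ elements. Let $N'=\si(N/e)$, viewed as a restriction of $N/e$. Let $V$ be the set of elements of $N'$ that lie on long lines of $N$ through $e$. Then $0<|V|\le\delta_N(e)$.

At most $\ell^3|V|$ triangles of $N$ lie on lines through $e$. Every other triangle of $N$ maps to a triangle of $N'$, and each triangle of $N'$ has at most $\ell^3$ preimages. A triangle of $N'$ with two elements outside $V$ has at most one preimage: those two elements lift uniquely, and the line they span in $N$ meets each line through $e$ at most once. So, by (\ref{drop}), at least $(\mu/\ell^3-1)|V|$ triangles of $N'$ have two or more elements in $V$. Let $G_0$ be the graph on $V$ whose edges are the pairs lying in a triangle of $N'$. A pair lies in fewer than $\ell$ triangles, so $G_0$ has at least $(\mu/\ell^4-1)|V|$ edges. Label each edge by the third element of one such triangle.

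Any label is used at most $\ell|V|$ times. An edge $uv$ with label $x$ gives a plane $\cl_N(\{e,u,v\})$ that contains $x$ and two long lines through $e$ avoiding $x$, and each plane arises from at most $\ell^2$ such edges. So a label that does not crowd $e$ is used at most $\alpha\ell^2$ times. Delete the edges whose labels crowd $e$, and keep one edge for each remaining label. This leaves a triangle graph on $V$ with at least
\[\frac{\mu/\ell^4-1-p_0\ell}{\alpha\ell^2}\,|V|\ge\xi r|V|\]
edges, where $\xi=\eta/(8\alpha\ell^6)$. It has a subgraph of minimum degree at least $\xi r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bigclique}]
Let $G$ be a triangle graph given by Lemma~\ref{trigraph}, in a simple minor $N$ of $M$, and let $n=|V(G)|\ge\xi r$. The labels are distinct, so $\xi rn/2\le|N|\le c_0r^2$. Hence $G$ has minimum degree at least $\rho n$, where $\rho=\xi^2/(2c_0)$.

Let $Z\subseteq V(G)$ have rank $j\ge1$ in $N$. Each vertex has, on average, at least $\rho j$ neighbours in a random $j$-element set $Y\subseteq V(G)$. So for some $Y$ there are at least $\rho j|Z|/2$ edges inside $Y\cup Z$. Their labels lie in a flat of rank at most $2j$, so $\rho j|Z|/2\le4c_0j^2$. Writing $D=8c_0/\rho$, we conclude that $|Z|\le D\,r_N(Z)$ for all $Z\subseteq V(G)$.

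Let $m=\lfloor\rho n/(4D)\rfloor$, and choose vertices $v_1,\dotsc,v_m$ independently and uniformly at random. Call $i$ \emph{free} if $v_i\notin\cl_N(\{v_j:j\ne i\})$. An index fails to be free with probability at most $Dm/n\le\rho/4$. So for $i\neq j$, with probability at least $\rho/2$, both indices are free and $v_iv_j$ is an edge. The vertices with free indices are distinct and independent in $N$. Thus $N$ has an independent set $I\subseteq V(G)$ such that $|I|\le m$ and $G[I]$ has at least $\frac\rho2\binom m2$ edges. The average degree of $G[I]$ is at least $\rho(m-1)/2$, which is at least a constant multiple of $r$. By Theorem~\ref{kt}, $G[I]$ has a $K_u$-minor with $u\ge r^{2/3}$.

Choose a spanning tree and a root in each branch set of this minor. Let $J$ be the set of labels of the tree edges, and let $B$ be the set of roots. The labels of a tree together with any one of its vertices span all its vertices. Since $I$ is independent, it follows that $B\cup J$ is independent and that, in $N/J$, each branch set lies in the parallel class of its root. The label of an edge between two branch sets therefore forms a triangle with their roots in $N/J$. So $N/J$ has a $B$-clique restriction.
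\end{proof}

\section{Surplus}\label{surplus}

We can now bound the surplus of almost all elements, without assuming any connectivity or a spanning clique. Let $k_0=p(p_0)$.

\begin{theorem}\label{few}
Let $\eta>0$. If $M\in\cM$ is simple and has sufficiently large rank $r$, then fewer than $\eta r^2$ elements of $M$ have surplus greater than $k_0$.
\end{theorem}

The proof repeats the following step.

\begin{lemma}\label{step}
Let $M\in\cM$, let $C$ be an independent set of $M$ with $|C|>p_0$, and let $N$ be a simple framed clique that is a spanning restriction of $M/C$ and has an $M(K_\theta)$-minor. Then there exists $f\in C$ such that $\gamma_{M/f}(e)\ge\gamma_M(e)$ for all but at most $p_0+h(\theta)$ elements $e$ of $N$.
\end{lemma}
\begin{proof}
The elements of $C\cup E(N)$ lie in distinct points of $M$.

Suppose first that $M$ is vertically $\theta$-connected. By Lemma~\ref{local} and the symmetry of badness, some $f\in C$ forms a bad pair with at most $p_0$ elements of $N$. Let $e$ be any other element of $N$, and let $X$ attain the maximum in the definition of $\gamma_M(e)$. We may take $X$ to be a flat. If $f\notin X$, then $(M/f)|X=M|X$. If $f\in X$, then contracting $f$ in $M|X$ lowers the rank by one and the loss of $e$ by at most $\alpha$. In both cases $\gamma_{M/f}(e)\ge\gamma_M(e)$.

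Now suppose that $E(M)$ has a partition into nonspanning sets $A,A'$ with $r_M(A)+r_M(A')\le r(M)+\theta$. By Lemma~\ref{star}, we may assume that $A'\cap E(N)$ spans $N$. Then $A'\cup C$ spans $M$, so there exists $f\in C-\cl_M(A')$. Also
\[r_M(A\cup C)+r_M(A'\cup C)\le r_M(A)+r_M(A')+|C|,\]
so $r_M(A\cup C)\le|C|+\theta$. Hence $E(N)\cap\cl_M(A)$ has rank at most $\theta$ in $N$, and has at most $h(\theta)$ elements. Let $e\in E(N)-\cl_M(A)$, and let $X$ attain $\gamma_M(e)$. Replacing $X$ by $X\cap\St_M(e)$ does not change the loss of $e$, so by Lemma~\ref{star} we may assume that $X\subseteq\cl_M(A')$. Then $(M/f)|X=M|X$, and again $\gamma_{M/f}(e)\ge\gamma_M(e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{few}]
Let $R$ be the set of elements with surplus greater than $k_0$, and suppose that $|R|\ge\eta r^2$. By Theorem~\ref{bigclique}, $M|R$ has a simple framed clique minor $N$ of rank $u\ge r^{2/3}$. Since $|N|\ge\binom{u+1}2$, Theorem~\ref{linear} shows that $N$ has an $M(K_\theta)$-minor. Choose an independent set $C$ of $M$ such that $N$ is a spanning restriction of $M/C$. Contract elements of $C$ one at a time, using Lemma~\ref{step}, until at most $p_0$ remain. This takes at most $r$ steps. We reach a member of $\cM_{p_0}$ in which at least
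\[\tfrac12r^{4/3}-(p_0+h(\theta))\,r\]
points have surplus greater than $k_0$. For large $r$ this contradicts Lemma~\ref{tame}.
\end{proof}

\section{Cones}\label{cones}

In this section we show how to carry a property of matroids to a minor with a nearly spanning clique, provided that few contractions destroy the property.

A class $\cP\subseteq\cM$ is \emph{$t$-robust} if each $M\in\cP$ has a flat $Z$ of rank at most $t$, called a \emph{guard}, such that $M/f\in\cP$ for all $f\in E(M)-Z$. The use of complete bipartite graphs in the next proof is taken from \cite[Section 5]{gn}.

\begin{lemma}\label{robust}
Let $\cP$ be a $t$-robust class whose members have arbitrarily large clique minors. For each $m\ge1$ there exists $M\in\cP$ with an $M(K_{m+1})$-restriction $R$ and a flat $Z$ of rank at most $t$ such that $E(M)=Z\cup\cl_M(E(R))$.
\end{lemma}
\begin{proof}
Let $q=m+t+1$. By the bipartite Ramsey theorem, there is an integer $n$ such that every colouring of the edges of $K_{n,n}$ with $h(t+1)$ colours has a monochromatic $K_{q,q}$. Let $M$ be a smallest member of $\cP$ with an $M(K_{2n})$-minor $N$, and write $N=(M/C)|E(N)$ with $C$ independent. By minimality, $C$ lies in a guard, so $|C|\le t$.

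Split the vertices of $K_{2n}$ into two halves, and let $T$ be the union of a spanning tree of each half. The edges between the halves are nonloops of $M/T$ and have rank at most $t+1$ there, so they lie in at most $h(t+1)$ parallel classes of $M/T$. One class contains the edge set $Y$ of a $K_{q,q}$. For $y\in Y$, the set $T\cup\{y\}$ spans $Y$ in $M$ and is independent in $M/C$. So $Y$ is skew to $C$, and $M|Y=N|Y\cong M(K_{q,q})$.

We now contract $m+1$ edges of a matching of this $K_{q,q}$, one at a time, while staying in $\cP$. This is possible because, after $j\le m$ steps, a perfect matching of the unused vertices is an independent set of size $q-j>t$, so has an element outside the current guard. The resulting matroid has an $M(K_{m+1})$-restriction.

Finally, take a smallest member of $\cP$ with an $M(K_{m+1})$-restriction $R$, and let $Z$ be a guard. An element outside both $Z$ and the closure of $E(R)$ could be contracted, so there is none.
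\end{proof}

A nonloop $e$ of $M$ is a \emph{$k$-cone} if $r_M(\St_M(e))\ge r(M)-k$. If $e$ is a $k$-cone of $M$ and $f\notin\cl_M(\{e\})$, then $e$ is a $k$-cone of $M/f$. Indeed, each long line through $e$ that avoids $f$ lies in a long line of $M/f$, and the rest of the line through $e$ and $f$ is spanned by $e$ in $M/f$.

The point of the next lemma is that its conclusion does not involve $t$.

\begin{lemma}\label{land}
Let $\cP$ be a $t$-robust class and let $k\ge0$. Suppose that, for each $n$, some member of $\cP$ has both an $M(K_n)$-minor and an independent set consisting of $t+1$ $k$-cones. Then $\cP\cap\cM_k\ne\varnothing$.
\end{lemma}
\begin{proof}
Let $\cP'$ consist of the members of $\cP$ that have an independent set $S$ of $t+1$ $k$-cones. Adding $S$ to a guard and taking the closure shows that $\cP'$ is $(2t+1)$-robust. Apply Lemma~\ref{robust} to $\cP'$ with $m=2t+k+2$, obtaining $M$, $R$ and a flat $Z'$ of rank at most $2t+1$. If a $k$-cone of $M$ were outside $\cl_M(E(R))$, then its star would lie in $Z'$ by Lemma~\ref{star}. This is impossible, as $r(M)-k>2t+1$.

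So some $M\in\cP$ has a clique restriction $R$ that spans an independent set $S$ of $t+1$ $k$-cones. Choose a smallest such $M$, and let $Z$ be a guard of $M$ for $\cP$. By minimality, $E(M)=Z\cup\cl_M(E(R))$. Since $r_M(Z)\le t$, there exists $e\in S-Z$, and Lemma~\ref{star} gives $\St_M(e)\subseteq\cl_M(E(R))$. Hence $r(R)\ge r(M)-k$. Contracting a basis of $M/E(R)$ makes $R$ spanning, so $M\in\cM_k$.
\end{proof}

\section{The Main Result}\label{final}

Write $h'(n)=h(n)-h(n-1)$. If $h'(n)>0$, then $\cM$ has an extremal matroid of rank exactly $n$. Let $M$ be an extremal matroid of large rank $n$. Every element of $M$ has loss at least $h'(n)$. Since $|M|\ge n^2/2$, Theorem~\ref{few} shows that at least $n^2/4$ elements $e$ have surplus at most $k_0$. Taking $X=\St_M(e)$ in the definition of surplus, we see that these elements satisfy
\begin{equation}\label{typical}
h'(n)\le\delta_M(e)\le\alpha\,r_M(\St_M(e))+k_0.
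\end{equation}
In particular, $h'(n)\le\alpha n+k_0$ for all large $n$. With the definition of $\alpha$, this gives $h(n)=\alpha\binom{n+1}2+O(n)$. So there is a largest integer $\beta$ for which
\[g(n)=h(n)-\alpha\tbinom{n+1}2-\beta n\]
is bounded below.

\begin{lemma}\label{exact}
There is an integer $s$ such that, if $M\in\cM$ is extremal of sufficiently large rank $n$ and $h'(n)\ge\alpha n+\beta$, then the set of elements of $M$ with loss greater than $\alpha n+\beta$ has rank less than $s$.
\end{lemma}
\begin{proof}
Let $k=k_0+|\beta|$. Call a nonloop $e$ of a matroid $N$ \emph{special} if either more than $p(k)$ points conflict with $e$, or $\delta_N(e)>\alpha r(N)+\beta$. By Lemma~\ref{tame}, and Lemma~\ref{rich} with $b=\beta+1$, there is an integer $s$ such that each member of $\cM_k$ has fewer than $s$ special points. Let $\cP$ consist of the members of $\cM$ that have an independent set of $s$ special elements. Then $\cP\cap\cM_k=\varnothing$. Let $t=s(p(k)+1)(\alpha+3)$.

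\begin{claim}
$\cP$ is $t$-robust.
\end{claim}
\begin{proof}[Proof of claim]
Let $S$ be an independent set of $s$ special elements of $N\in\cP$. For each $e\in S$ we choose a set $X_e$, containing $e$, of rank at most $(p(k)+1)(\alpha+3)$. If more than $p(k)$ points conflict with $e$, we use Lemma~\ref{witness} to choose $X_e$ so that this is also true in $N|X_e$. Otherwise, $X_e$ consists of $e$ and all elements that conflict with $e$.

Let $Z$ be the closure of the union of the sets $X_e$, and let $f\notin Z$. Then $N|Z$ is a restriction of $N/f$. So $S$ is independent in $N/f$, and each $e$ of the first kind is still special. If $e$ is of the second kind, then $\delta_N(e)>\alpha r(N)+\beta$ and $\{e,f\}$ is not bad, so
\[\delta_{N/f}(e)\ge\delta_N(e)-\alpha>\alpha r(N/f)+\beta.\]
Thus $N/f\in\cP$, and $Z$ is a guard.
\end{proof}

If the lemma fails for $s$, then $\cP$ contains extremal matroids of arbitrarily large rank $n$ with $h'(n)\ge\alpha n+\beta$. These have arbitrarily large clique minors by Theorem~\ref{linear}. By (\ref{typical}), each has at least $n^2/4$ elements that are $k$-cones, and once $n^2/4>h(t)$ these include an independent set of size $t+1$. Lemma~\ref{land} now gives $\cP\cap\cM_k\neq\varnothing$, a contradiction.
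\end{proof}

We can now prove Theorem~\ref{main}, in the following form.

\begin{theorem}\label{maintech}
There is an integer $c$ such that, for all sufficiently large $n$, we have $h(n)=\alpha\binom{n+1}2+\beta n+c$, and some extremal rank-$n$ matroid in $\cM$ has an $M(K_{n+1})$-restriction.
\end{theorem}
\begin{proof}
Suppose that $n$ is large and $h'(n)>\alpha n+\beta$. Then there is an extremal matroid of rank $n$, and all its elements have loss greater than $\alpha n+\beta$. This contradicts Lemma~\ref{exact}. So the integer sequence $g(n)$ is eventually nonincreasing. It is bounded below, so it is eventually constant. This proves the formula, and shows that $h'(n)=\alpha n+\beta$ for all large $n$.

Let $\cE$ be the class of matroids $M\in\cM$ with $\elem(M)=h(r(M))$. It has members of every large rank, so by Theorem~\ref{linear} its members have arbitrarily large clique minors. If $M\in\cE$ has large rank $n$, and $f$ is a nonloop with $\delta_M(f)\le\alpha n+\beta$, then $\elem(M/f)\ge h(n-1)$ and so $M/f\in\cE$. By Lemma~\ref{exact} applied to $\si(M)$, the other elements lie in a flat of rank less than $s$. For members of bounded rank we may use the whole ground set as a guard. So $\cE$ is $t$-robust for some $t$.

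Let $n$ be so large that $h'(j)>h(t)$ for all $j\ge n$. Lemma~\ref{robust} gives $M\in\cE$ with an $M(K_{n+1})$-restriction $R$ such that at most $h(t)$ points lie outside $\cl_M(E(R))$. If $j=r(M)>n$, then $h(j)=\elem(M)\le h(j-1)+h(t)$, which is false. So $r(M)=n$, and $\si(M)$ is the required matroid.
\end{proof}

It remains to deduce Corollary~\ref{conjs}, where now $a=\alpha$. The passage from a polynomial growth rate to connectivity is a short calculation; compare \cite{gvz}.

\begin{proof}[Proof of Corollary~\ref{conjs}]
Let $M$ be extremal of large rank $n$, and suppose that $M$ is not vertically $k$-connected. Then $E(M)$ has a partition $(A,A')$ with $r_M(A')=n-d$ and $r_M(A)\le d+k$, where $1\le d\le n/2$. So $h(n)-h(n-d)\le h(d+k)$. By Theorem~\ref{maintech}, the left side is at least $d(\frac34\alpha n+\beta)$. The right side is at most $\frac12\alpha d^2+O(d)\le d(\frac14\alpha n+O(1))$. For large $n$ this is a contradiction.

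For the second part, let $M\in\cM_0$ be extremal of large rank $n$, as given by Theorem~\ref{maintech}. Let $(F,V)$ be a thin chart of $M$ of width at most $w(0)$. Then $|V|=n+O(1)$, only $O(n)$ elements have support of size at most one, and $|M|=\alpha\binom{|V|}2+O(n)$. So $|E_{uv}|=\alpha$ for all but $O(n)$ pairs of vertices. By Tur\'an's theorem, there is a set $V'$ of $\Omega(n)$ vertices in which every pair has this property. After discarding at most $w(0)$ vertices, we may assume that $V'$ is independent in $M/F$. For each $U\subseteq V'$, the restriction of $M$ to $\{x:\sigma(x)\subseteq U\}$ is then an $(\alpha,r_M(F))$-frame matroid of rank $r_M(F)+|U|$. Some value $t\le w(0)$ of $r_M(F)$ occurs for infinitely many $n$, and this $t$ is as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ggw}
J. Geelen, B. Gerards, G. Whittle,
The highly connected matroids in minor-closed classes,
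Ann. Comb. 19 (2015) 107--123. arXiv:1312.5012.

\bibitem{gkw}
J. Geelen, J.P.S. Kung, G. Whittle,
Growth rates of minor-closed classes of matroids,
J. Combin. Theory Ser. B 99 (2009) 420--427.

\bibitem{gn}
J. Geelen, P. Nelson,
Matroids denser than a clique,
J. Combin. Theory Ser. B 114 (2015) 51--69. arXiv:1409.0777.

\bibitem{gnexp}
J. Geelen, P. Nelson,
The densest matroids in minor-closed classes with exponential growth rate,
Trans. Amer. Math. Soc. 369 (2017). arXiv:1410.7676.

\bibitem{gnspan}
J. Geelen, P. Nelson,
The structure of matroids with a spanning clique or projective geometry,
J. Combin. Theory Ser. B 127 (2017) 65--81. arXiv:1602.05132.

\bibitem{gnw}
J. Geelen, P. Nelson, Z. Walsh,
Excluding a line from $\mathbb C$-representable matroids,
Mem. Amer. Math. Soc. 303 (2024). arXiv:2101.12000.

\bibitem{gw}
J. Geelen, G. Whittle,
Cliques in dense $\mathrm{GF}(q)$-representable matroids,
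J. Combin. Theory Ser. B 87 (2003) 264--269.

\bibitem{gvz}
K. Grace, S.H.M. van Zwam,
On perturbations of highly connected dyadic matroids,
arXiv:1712.07702.

\bibitem{kos}
A.V. Kostochka,
Lower bound of the Hadwiger number of graphs by their average degree,
Combinatorica 4 (1984) 307--316.

\bibitem{kl}
M.E. Kroeker, B. Lund,
Ordinary lines, point degrees, and matroid density,
arXiv:2610.21415.

\bibitem{nnr}
P. Nelson, S. Norin, F. Rivera Omana,
On the density of matroids omitting a complete-graphic minor,
arXiv:2306.15061.

\bibitem{oxley}
J.G. Oxley,
Matroid Theory (2nd edition),
Oxford University Press, 2011.

\bibitem{ow}
J. Oxley, Z. Walsh,
$2$-modular matrices,
arXiv:2105.04525.

\bibitem{pswx}
J. Paat, I. Stallknecht, Z. Walsh, L. Xu,
On the column number and forbidden submatrices for $\Delta$-modular matrices,
SIAM J. Discrete Math. 38 (2024) 1--18.

\bibitem{pwx}
J. Paat, Z. Walsh, L. Xu,
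The column number for $3$-modular matrices,
arXiv:2509.13463.

\bibitem{tho}
A. Thomason,
An extremal function for contractions of graphs,
Math. Proc. Cambridge Philos. Soc. 95 (1984) 261--265.

\end{thebibliography}
\end{document}
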